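# Partial Interpolation in Characteristic Two: Shorter Linear Locally Decodable Codes and Efficient Distributed Point Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present two perfectly private three-server schemes over $\mathbb F_2$. The first gives linear binary three-query locally decodable codes of length $2^{2^{O((\log\log N)^2(\log\log\log N)^3)}}$ for $N$-bit messages. This lowers the exponent of $\log\log N$ in the bound of Ball, Podolskii and Prior from $3$ to $2+o(1)$. The second is a distributed point function on $n$-bit inputs whose key length and evaluation time are both $2^{O((\log n\log\log n)^5)}$. It answers their question on efficient evaluation, at the price of a larger quasipolynomial key, and extends to homomorphic secret sharing for $\mathsf{ACC}^0$. Both schemes use the mod-$M$ transform of Karpuk and Tajeddine, with one server standing in for all $M$ worker nodes.

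## I. Introduction

### A. Background and Motivation

A user who delegates a computation to several servers often wishes to hide the input from each of them, and to receive very short answers. A *three-server scheme* for a class $\mathcal F$ of functions $\{0,1\}^n\to\mathbb F_2$ maps an input $x$ to random keys $k_1,k_2,k_3$, each of whose distribution is independent of $x$. It must satisfy
$$f(x)=\mathrm{Eval}_1(f,k_1)+\mathrm{Eval}_2(f,k_2)+\mathrm{Eval}_3(f,k_3)\qquad\text{for all } f\in\mathcal F. \tag{1}$$
This is additive homomorphic secret sharing [13] with perfect privacy.

Two classes are of particular interest. If $\mathcal F$ contains all functions, then listing all possible answers gives a linear three-query *locally decodable code* (LDC) [4] for messages of length $N=2^n$. If $\mathcal F$ consists of the indicators $\delta_y$ of single points, one obtains a *distributed point function* (DPF) [10], [11]. The main cost of an LDC is its length. For a DPF the running time matters equally, since the domain is usually far too large to enumerate.

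Ball, Podolskii and Prior [2] recently obtained keys of length $2^{O(\log^2n)}$ over a prime field of order greater than $4n$. Over $\mathbb F_2$ their bound is $2^{O(\log^3n)}$. They ask [2, Section 1.4] whether the cubic exponent can be lowered to a square, and whether the binary point function can be evaluated in time polynomial in the key length and $n$. These are the two problems we consider.

### B. Related Work

Private information retrieval originated with [3]. Matching vector families led to the codes of Yekhanin [5] and Efremenko [6], and to the protocols of [7], [8], [9]. They also underlie the information-theoretic DPFs of [11], [12]. With a constant number of servers, all these constructions have keys of length $2^{n^{\Omega(1)}}$. Barkol and Ishai [14] handle constant-depth circuits efficiently, using polylogarithmically many servers.

The closest work is [2], and we take our framework from it. This includes the masked products, the separation of public and hidden degree, the reduction of public degree in rounds, and the passage from a low-degree remainder to (1). The faster reduction of [2] divides by a large factorial, so it is unavailable in characteristic two. Our contribution is a different reduction step and two ways of iterating it.

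The step starts from the mod-$M$ transform, which Karpuk and Tajeddine [1] used in distributed matrix multiplication to extract selected coefficients from evaluations at roots of unity. Such sums also drive the algorithm of Cook and Mertz [15]. We combine the transform with a lemma of Hegedűs [16], which we extend to many simultaneous congruences.

### C. Outline and Summary of Main Contributions

1. Section II develops two forms of partial interpolation. The new one is Theorem II.4.
2. Section III describes the general scheme, proves the reduction step (Theorem III.4), and ends with an example.
3. Section IV treats arbitrary functions with keys of length $2^{O(\log^2n\,(\log\log n)^3)}$ and derives the codes (Corollary IV.3). This reaches the exponent asked for in [2] up to the factor $(\log\log n)^3$, which we do not remove.
4. Sections V and VI give a scheme with quasipolynomial running time (Theorem VI.1). It covers point functions and $\mathsf{ACC}^0$ circuits.
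5. Section VII compares the results with earlier ones, and Section VIII lists open questions.

### D. Notation

Logarithms are to base two, $[n]=\{1,\dots,n\}$, and $u_T=\prod_{i\in T}u_i$. The degree of a function on a Boolean cube is that of its multilinear polynomial. For an integer $B\ge0$, let $\mathrm{dig}_a(B)=\lfloor B/2^a\rfloor \bmod 2$, and let $E_a(B)\in\mathbb F_2$ indicate whether $B\equiv-1\pmod{2^a}$. By Lucas' theorem,
$$\mathrm{dig}_a(B)\equiv\binom B{2^a},\qquad E_a(B)\equiv\binom B{2^a-1}\pmod 2. \tag{2}$$

A *list* $\Lambda$ is a sequence whose entries are Boolean variables or the constant $1$, with repetitions allowed. Its weight $|\Lambda|$ is the integer sum of its entries. The elementary symmetric polynomial $e_j(\Lambda)$ has degree at most $j$ and equals $\binom{|\Lambda|}j$ at Boolean points. It can be evaluated at any point in time polynomial in the length of $\Lambda$.

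Throughout, $\kappa\ge1$ is an integer to be chosen, and
$$r=2^\kappa,\qquad b=2\kappa+1,\qquad s=5rb,\qquad \mathbb K=\mathbb F_{2^r},\qquad M=2^r-1.$$
We fix an $\mathbb F_2$-basis of $\mathbb K$ and write $\zeta_1,\dots,\zeta_r\in\{0,1\}$ for the coordinates of $\zeta\in\mathbb K$.

## II. Partial Interpolation in Characteristic Two

### A. The mod-$M$ Transform

The $M$-th roots of unity are exactly the elements of $\mathbb K^\times$, and $M=1$ in $\mathbb K$. The mod-$M$ transform of [1] therefore takes the form
$$\widehat h(X)=\sum_{\zeta\in\mathbb K^\times}\zeta\,h(\zeta X).$$
It retains the terms of $h$ whose exponents are $-1$ modulo $M$, because $\sum_\zeta\zeta^j$ is $1$ when $M\mid j$ and $0$ otherwise.

**Proposition II.1.** *If $H$ is a multivariate polynomial over $\mathbb K$ of degree less than $M$, then for all vectors $\gamma,\sigma$,*
$$H(\gamma)=\sum_{\zeta\in\mathbb K^\times}H(\gamma+\zeta^{-1}\sigma).$$

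*Proof.* The exponents of $h(X)=X^{M-1}H(\gamma+X\sigma)$ lie between $M-1$ and $2M-2$. Hence $\widehat h(X)=H(\gamma)X^{M-1}$. Set $X=1$ and replace $\zeta$ by $\zeta^{-1}$. ∎

In [1], the $M$ summands of the transform are computed by $M$ different workers. Our server will be able to compute at most one summand of each such sum, selected by a congruence condition on a string that it sees. We now construct the selection rule.

### B. Interpolation from a Congruence Class

**Lemma II.2** (Hegedűs [16]). *If $Q:\{0,1\}^{2r-1}\to\mathbb F_2$ has degree less than $r$, then $Q(0)=\sum_{|\varepsilon|=r}Q(\varepsilon)$, where $|\varepsilon|$ is the Hamming weight.*

*Proof.* For a monomial of degree $j<r$, the sum is $\binom{2r-1-j}{r-1}$. By (2), this is odd exactly when $j=0$. ∎

**Definition II.3.** Divide $X\in\{0,1\}^s$ into $5r$ *slots* of $b$ bits. Since $2^b=r\cdot2r$, we may read each slot as a pair consisting of a *type* in $[r]$ and a *value* in $\mathbb Z/2r$. Choose this bijection so that the all-ones slot has value $0$. Let $z_i(X)\in\mathbb Z/2r$ be the sum of the values of the slots of type $i$, and put $z=(z_1,\dots,z_r)$.

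Each $z_i$ is a sum of functions of $b$ bits. It is thus represented by an integer polynomial of degree at most $b$, which we also call $z_i$. The all-ones string $\mathbf 1$ has $z(\mathbf 1)=0$.

**Theorem II.4.** *For each $\zeta\in\mathbb K$ there is a function $\nu_\zeta:\{0,1\}^s\to\mathbb F_2$, computable in time $2^{O(s)}$, such that:*

1. *if $\nu_\zeta(X)=1$, then $z_i(X)\equiv r\zeta_i\pmod{2r}$ for all $i$;*
2. *$X_1\cdots X_s+\nu_\zeta$ has degree at most $s-r$.*

*Proof.* Let $Q$ have degree less than $r$, and let $\mathbf e_i$ be a unit vector of $(\mathbb Z/2r)^r$. We claim that if $Q$ vanishes on a level set $z^{-1}(q)$, then it vanishes on $z^{-1}(q+r\mathbf e_i)$.

Take $X$ in the second set, and pair up slots of equal type. At most $r$ slots remain unpaired, so we can choose $2r-1$ disjoint pairs. On each pair consider the move
$$(j,v),\ (j,v')\ \longmapsto\ (j,v+v'),\ (i,1),$$
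which adds $\mathbf e_i$ to $z$. For $\varepsilon\in\{0,1\}^{2r-1}$, let $X(\varepsilon)$ result from making the moves selected by $\varepsilon$. Each bit of $X(\varepsilon)$ depends on at most one bit of $\varepsilon$, so $Q(X(\varepsilon))$ has degree less than $r$ in $\varepsilon$. When $|\varepsilon|=r$ we have $z(X(\varepsilon))=q+2r\mathbf e_i=q$, and so $Q(X(\varepsilon))=0$. Lemma II.2 now gives $Q(X)=0$, as claimed.

Let $Z=z^{-1}(r\zeta_1,\dots,r\zeta_r)$. Apply the claim once for each $i$ with $\zeta_i=1$. This shows that every $Q$ of degree less than $r$ which vanishes on $Z$ also vanishes at $\mathbf 1$. By linear algebra there is a function $\nu_\zeta$ supported on $Z$ with
$$\sum_X\nu_\zeta(X)Q(X)=Q(\mathbf 1)\qquad\text{whenever }\deg Q<r.$$
Gaussian elimination finds it in time $2^{O(s)}$.

Put $W=X_1\cdots X_s+\nu_\zeta$, so that $\sum_XW(X)Q(X)=0$ for all such $Q$. Suppose $X_J$ is a monomial of maximal degree in $W$ and $|J|>s-r$. Then $Q=X_{[s]\setminus J}$ has degree less than $r$ and $\sum_XW(X)Q(X)=1$, a contradiction. ∎

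## III. The Three-Server Construction

### A. A General Masking Scheme

The following is the masking of [2], with words taken modulo a power of two.

**Definition III.1.** The *masking scheme* with positive integer parameters $(\ell,t,w,C)$ acts on $x\in\{0,1\}^n$ as follows.

1. Choose $\alpha\in(\mathbb Z/2^\ell)^n$ uniformly. Let $u\in\{0,1\}^{n\ell}$ consist of the binary digits of $x+\alpha \bmod 2^\ell$. The digits of $\alpha$ are the *hidden bits* of round $0$.
2. In round $k=1,\dots,C$, take each hidden bit $\gamma$ of an earlier round and each $T\subseteq[n\ell]$ with $|T|\le t$. Choose a fresh uniform *pad* $\beta_{k,\gamma,T}\in\mathbb Z/2^w$ and form the *word*
$$v_{k,\gamma,T}=\beta_{k,\gamma,T}+\gamma u_T \bmod 2^w.$$
The digits of these pads are the hidden bits of round $k$.
3. Let $\rho$ consist of all hidden bits, and let $\tau$ consist of $u$ and all words.

The strings $\rho$ and $\tau$ have the same length
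$$R\le n\ell\,\bigl(1+w(n\ell+1)^t\bigr)^C. \tag{3}$$
A function of $(u,\rho)$ is *public* if it is determined by $\tau$. A *term of age $k$* is a product $F(u)H(\rho)$, where $F$ is $\mathbb F_2$-valued and $H$ is a polynomial over $\mathbb K$ in the hidden bits of rounds $0,\dots,k$. Its *public degree* is $\deg F$ and its *hidden degree* is $\deg H$.

### B. Decodability and Privacy

**Definition III.2.** A function $f$ is *decodable in degree $D$* if there are $\mathbb K$-valued functions $\Pi$ and $c_T$ such that, for all $x$ and $\rho$,
$$f(x)=\Pi(\tau)+\sum_{|T|\le D}c_T(\rho)\,u_T. \tag{4}$$

**Proposition III.3** (cf. [2]). *If every $f\in\mathcal F$ is decodable in degree $D$, then $\mathcal F$ has a three-server scheme whose keys are uniform strings of at most $R+(n\ell+1)^D$ bits.*

*Proof.* Apply to (4) an $\mathbb F_2$-linear map $\mathbb K\to\mathbb F_2$ which fixes $1$. We may then assume that $\Pi$ and the $c_T$ take values in $\mathbb F_2$. Put $\phi(u)=(u_T)_{|T|\le D}$, and let $\eta$ be an independent uniform vector of the same length. The keys are
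$$k_1=\tau,\qquad k_2=(\rho,\eta),\qquad k_3=(\rho,\eta+\phi(u)).$$
The first server answers $\Pi(\tau)$. Each other server answers the inner product of $(c_T(\rho))_T$ with the second part of its key. Then (1) follows from (4).

The string $u$ is uniform and every word has a fresh pad, so $k_1$ is uniform. The other keys are uniform because $\eta$ is independent of $\rho$. ∎

### C. The Reduction Step

**Theorem III.4.** *Let $FH$ be a term of age $k<C$ with $\deg H<M$, and let $0\le A<w$. Let $p_\zeta(u)$, for $\zeta\in\mathbb K^\times$, be $\mathbb F_2$-valued functions. Suppose there are integer polynomials $\tilde z_1,\dots,\tilde z_r$ of degree at most $t$ such that*
$$p_\zeta(u)=1\ \Longrightarrow\ \tilde z_i(u)\equiv2^A\zeta_i\pmod{2^{A+1}}\quad\text{for all } i. \tag{5}$$
*Then there are polynomials $H_\zeta$ of degree at most $2^A\deg H$, in the hidden bits of rounds $0,\dots,k+1$, such that*
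$$FH=\sum_\zeta p_\zeta H_\zeta+\sum_\zeta(F+p_\zeta)H_\zeta \tag{6}$$
*and the first sum is public.*

*Proof.* On Boolean points write $\tilde z_i\equiv\sum_{|T|\le t}\theta_{i,T}u_T\pmod{2^w}$, with $0\le\theta_{i,T}<2^w$. Regard pads and words as integers in $[0,2^w)$. For each variable $\gamma$ of $H$, put
$$B_{\gamma,i}=\sum_T\theta_{i,T}\,\beta_{k+1,\gamma,T},\qquad Y_{\gamma,i}=\sum_T\theta_{i,T}\,v_{k+1,\gamma,T}.$$
Then $Y_{\gamma,i}\equiv B_{\gamma,i}+\gamma\tilde z_i(u)\pmod{2^w}$. Let $\sigma_\gamma,y_\gamma\in\mathbb K$ have coordinates $\mathrm{dig}_A(B_{\gamma,i})$ and $\mathrm{dig}_A(Y_{\gamma,i})$, respectively. Note that $y_\gamma$ is public.

The integer $B_{\gamma,i}$ is the weight of a list of hidden bits of round $k+1$, of length at most $4^w(n\ell+1)^t$. By (2), its $A$-th digit is $e_{2^A}$ of that list. Thus $\sigma_\gamma$ is a polynomial of degree at most $2^A$ in these bits.

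Define $H_\zeta$ by substituting $\gamma+\zeta^{-1}\sigma_\gamma$ for each variable $\gamma$ of $H$. The degree bound follows. Proposition II.1 gives $H=\sum_\zeta H_\zeta$, and hence (6).

Suppose $p_\zeta(u)=1$. By (5), we have $Y_{\gamma,i}\equiv B_{\gamma,i}+2^A\gamma\zeta_i\pmod{2^{A+1}}$, so $y_\gamma=\sigma_\gamma+\gamma\zeta$. Therefore, for all $u$ and $\rho$,
$$\sum_\zeta p_\zeta(u)H_\zeta(\rho)=\sum_\zeta p_\zeta(u)\,H\bigl((\zeta^{-1}y_\gamma)_\gamma\bigr), \tag{7}$$
and the right side is public. ∎

### D. An Example: $r=2$, $M=3$, and $A=1$

Let $H=\gamma\gamma'$ and $F=F_1F_2$, where $F_1=u_1u_2u_3$ and $F_2=u_4u_5u_6$. Let $\tilde z_i$ count the zeros in the $i$-th triple, and let $G_i$ indicate that $\tilde z_i=2$. Then $\lambda_i=F_i+G_i$ is the parity of that triple. The functions
$$p_{(1,0)}=G_1F_2,\qquad p_{(0,1)}=F_1G_2,\qquad p_{(1,1)}=G_1G_2$$
satisfy (5). The corresponding sums $F+p_\zeta$ are
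$$\lambda_1F_2,\qquad F_1\lambda_2,\qquad \lambda_1F_2+F_1\lambda_2+\lambda_1\lambda_2.$$
One round of words modulo $4$ thus lowers the public degree from $6$ to $4$.

Here each coordinate of $\zeta$ has its own block of variables. With $r$ such blocks, the degree would fall only by a fraction of order $1/r$. Theorem II.4 lets the coordinates share their variables, which raises this fraction to $r/s=\Omega(1/\log r)$. Both constructions below depend on this gain.

## IV. Short Keys for Arbitrary Functions

In this section we take
$$\ell=1,\qquad t=b,\qquad w=\kappa+1,\qquad C=\lceil80\,b\ln n\rceil.$$
Let $\kappa$ be least such that $n(9r)^C<M$. Since $C\log(9r)=O(\kappa^2\log n)$, we have $r=O(\log n\,(\log\log n)^2)$ and $b=O(\log\log n)$.

### A. One Round

We apply Theorem III.4 to many blocks at once. An error-correcting code shares the hidden degree among the blocks, so that it grows slowly.

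**Lemma IV.1.** *Let $u_SH$ be a term of age $k<C$. Suppose $|S|\ge s$ and $H$ is a product of at most $m$ hidden bits, where $n\le m<M$. Then $u_SH$ is a public function plus terms of age $k+1$, each of public degree at most $(1-\frac1{80b})|S|$ and hidden degree at most $9rm$.*

*Proof.* Put $L=\lfloor|S|/s\rfloor$ and $g=\lceil L/8\rceil$. Partition $S$ into blocks $S_1,\dots,S_L$ of size $s$ and a remainder $S_0$.

There is a binary linear code of length $L$, dimension $g$ and minimum distance greater than $L/4$. This is the Gilbert–Varshamov argument. A ball of radius $L/4$ has at most $2^{0.82L}$ points, so the balls around a code of dimension less than $L/8$ do not cover $\mathbb F_2^L$, and the code can be enlarged.

Write $H$ as a product of $g$ monomials of degree at most $\lceil m/g\rceil\le8m/L+1$. Let $P=(P_1,\dots,P_L)$ be the encoding of this vector of monomials. Each $P_i$ has degree at most $\lceil m/g\rceil<M$.

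Let $\Phi(Y)=\sum_Jd_JY_J$ be the multilinear indicator of the ball of radius $L/8$ around the encoding of $(1,\dots,1)$. For each Boolean assignment to the hidden bits, $\Phi$ is constant and equal to $H$ on the ball of radius $L/8$ around $P$. Expand
$$\Phi(P+Y)=\sum_J\Phi_J(P)\,Y_J,$$
where $\Phi_J$ is multilinear in the $P_i$ with $i\notin J$. The value $\Phi_J(P)$ is the sum of $\Phi$ over the points which agree with $P$ outside $J$. Hence $\Phi_\emptyset(P)=H$, and $\Phi_J(P)=0$ for $1\le|J|\le L/8$.

Apply Theorem III.4 to $u_{S_i}P_i$ with $A=\kappa$. For $p_\zeta$ and $\tilde z$, use the functions $\nu_\zeta$ and $z$ of Theorem II.4 on the variables of $S_i$. We obtain public functions
$$\Pi_i=u_{S_i}P_i+\Delta_i,$$
where $\Delta_i$ is a sum of terms of public degree at most $s-r$ and hidden degree at most $r(8m/L+1)$. Expanding the products gives
$$u_{S_0}\sum_Jd_J\prod_{i\in J}\Pi_i\prod_{i\notin J}u_{S_i}
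=u_{S_0}\sum_J\Phi_J(P)\prod_{i\in J}\Delta_i\prod_{i\notin J}u_{S_i}.$$
The left side is public. On the right, $J=\emptyset$ contributes $u_SH$, and every other nonzero summand has $|J|>L/8$. Since $L\ge|S|/(2s)$, such a summand has public degree at most
$$|S|-\frac{rL}8\le|S|-\frac{r|S|}{16s}=\Bigl(1-\frac1{80b}\Bigr)|S|.$$
Its hidden degree is at most $Lr(8m/L+1)\le9rm$, because $L\le n\le m$. ∎

### B. Key Length and Code Length

**Theorem IV.2.** *The class of all functions $\{0,1\}^n\to\mathbb F_2$ has a three-server scheme with uniform keys of length $2^{O(\log^2n\,(\log\log n)^3)}$.*

*Proof.* Expand $f(x)=f(u+\alpha)$ over $\mathbb F_2$ into monomials. These are terms of age $0$ with both degrees at most $n$. In each round, apply Lemma IV.1 to every monomial of public degree at least $s$, and expand the result as a $\mathbb K$-linear combination of monomials.

After $k\le C$ rounds the hidden degree is at most $n(9r)^k<M$, so the lemma remains applicable. Since $n(1-\frac1{80b})^C\le1$, all public degrees are below $s$ after $C$ rounds. Thus $f$ is decodable in degree $s$.

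By (3), we have $\log R=O(Cb\log n)=O(\log^2n\,(\log\log n)^2)$. Also $s=O(\log n\,(\log\log n)^3)$. Proposition III.3 gives the result. ∎

**Corollary IV.3.** *There is a linear binary code for $N$-bit messages, of length*
$$2^{2^{O((\log\log N)^2(\log\log\log N)^3)}},$$
*with the following property. If a fraction $\delta$ of a codeword is corrupted, any message bit can be recovered from three nonadaptive queries with probability at least $1-3\delta$.*

*Proof.* Take $n=\lceil\log N\rceil$ and view the message, padded with zeros, as a function $f$. Fix the answers of Theorem IV.2 for each $\delta_y$, and extend them linearly to $f=\sum_yf(y)\delta_y$.

The codeword consists of three tables, each listing one server's answers on all keys. Repeat the first table so that all three have equal length. To recover $f(x)$, generate keys for $x$ and add the three corresponding entries, using a uniformly random copy of the first table. Each query is uniform in its third of the codeword. The corrupted fractions of the three parts sum to $3\delta$, so a union bound finishes the proof. ∎

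## V. A Scheme for Counting Functions

The proof of Theorem IV.2 handles exponentially many monomials. We now keep the terms in factored form, so that only quasipolynomially many arise.

**Definition V.1.** A *counting function* has the form $f(x)=g(\sum_{i\in I}x_i)$, where the sum is over the integers. It is specified by $I\subseteq[n]$ and $g:\{0,\dots,n\}\to\mathbb F_2$.

In this section and the next we take
$$\ell=\lceil\log(n+1)\rceil,\qquad t=b(\kappa+1),\qquad w=\ell t,\qquad C=10\,b\ell^2.$$
Let $\kappa$ be least such that $r\ge\ell+wC+1$. Since $wC=O(\kappa^3\ell^3)$, we have $r=O(\ell^3\log^3\ell)$ and $b=O(\log\ell)$.

### A. Splitting and Lowering

A *factor of level $a\ge1$* is a function $E_a(|\Lambda|)=e_{2^a-1}(\Lambda)$, where $\Lambda$ is a list over the bits of $u$ of length at most $4^\ell$. Factors of level $1$ are affine. A *product term* is a term $FH$ in which $F$ is given as a product of factors. Different factors may share variables.

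We use two operations. The first, *splitting*, groups the monomials of a factor by the position of their middle entry:
$$e_{2^{a+1}-1}(\Lambda)=\sum_j e_{2^a-1}(\Lambda_{<j})\cdot\Lambda_j\cdot e_{2^a-1}(\Lambda_{>j}). \tag{8}$$
It replaces a product term by at most $4^\ell$ others. In each of them, one factor of level $a+1$ has become two factors of level $a$ and one of level $1$. The second operation is *lowering*.

**Lemma V.2.** *Let $1\le a<\ell$. Let $FH$ be a product term of age $k<C$, with $\deg H<M$ and at least $s$ factors of level $a+1$. Then $FH$ is a public function plus at most $2^{r+s}$ product terms of age $k+1$ and hidden degree at most $2^w\deg H$. In each of these, at least $r$ factors have dropped from level $a+1$ to level $a$, and the other factors are unchanged.*

*Proof.* Let $\Lambda^1,\dots,\Lambda^s$ be the lists of $s$ factors of level $a+1$, and put $X_j=\mathrm{dig}_a(|\Lambda^j|)$. Since $E_{a+1}=E_a\cdot\mathrm{dig}_a$, we have $F=G\,X_1\cdots X_s$, where $G$ is $F$ with these $s$ factors lowered to level $a$. Set $p_\zeta=G\,\nu_\zeta(X)$.

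To verify (5), we use a modulus-amplifying polynomial of the kind found in [17]. For an integer $\omega\ge0$,
$$\omega\bmod2=\frac{1-(1-2)^\omega}2=\sum_{j\ge1}(-2)^{j-1}\binom\omega j.$$
Modulo $2r=2^{\kappa+1}$, only the summands with $j\le\kappa+1$ matter. Moreover, $2^{j-1}/j!$ has odd denominator in lowest terms. Hence there is $\pi\in\mathbb Z[Y]$ of degree at most $\kappa+1$ with $\pi(\omega)\equiv(\omega\bmod2)\pmod{2r}$. Define
$$\omega_j=\frac{|\Lambda^j|-2^a+1}{2^a},\qquad \tilde z_i=2^{at}\,z_i\bigl(\pi(\omega_1),\dots,\pi(\omega_s)\bigr).$$
As a polynomial in $u$, each $\tilde z_i$ has degree at most $b(\kappa+1)=t$. The factor $2^{at}$ makes its coefficients integers.

Suppose $p_\zeta(u)=1$. Then $G=1$, so each $\omega_j$ is a nonnegative integer of parity $X_j$. By Theorem II.4,
$$z_i\bigl(\pi(\omega_1),\dots,\pi(\omega_s)\bigr)\equiv z_i(X)\equiv r\zeta_i\pmod{2r}.$$
Thus (5) holds with $A=at+\kappa<w$, and Theorem III.4 applies.

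Finally, $F+p_\zeta=G\cdot(X_1\cdots X_s+\nu_\zeta(X))$ is a sum of at most $2^s$ products $GX_J$ with $|J|\le s-r$. Each $GX_J$ is $F$ with the factors indexed by $[s]\setminus J$ lowered to level $a$. There are fewer than $2^r$ values of $\zeta$. ∎

### B. Decodability of Counting Functions

**Theorem V.3.** *Every counting function is decodable in degree $2s\ell$.*

*Proof.* Let $U$ and $V$ be the sums over $i\in I$ of $(x_i+\alpha_i)\bmod2^\ell$ and of $\alpha_i$, respectively, with all summands in $[0,2^\ell)$. Then $\sum_{i\in I}x_i\equiv U-V\pmod{2^\ell}$. Since $n<2^\ell$, we may extend $g$ by zero to $\mathbb Z/2^\ell$ and write
$$f(x)=\sum_{0\le j,j'<2^\ell}g(j'-j)\,E_\ell(U+j)\,E_\ell(V+j'). \tag{9}$$
Both $U+j$ and $V+j'$ are weights of lists of length at most $4^\ell$, over the bits of $u$ and the hidden bits of round $0$, respectively. Each nonzero summand is therefore a product term of age $0$, with one factor of level $\ell$ and hidden degree below $2^\ell$.

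Process the terms in phases $a=\ell-1,\dots,1$. In phase $a$, apply Lemma V.2 to a term as long as it has at least $s$ factors of level $a+1$. Once fewer than $s$ remain, split each of them by (8). At the end of the phase, all levels are at most $a$.

We check that Lemma V.2 always applies. Follow one term through the process. Lowering preserves the number of factors, and splitting adds fewer than $2s$ factors per phase. There are thus never more than $2s\ell$ factors. Each lowering removes at least $r$ factors from level $a+1$, so a phase contains at most $2s\ell/r=10b\ell$ lowerings. The total number of lowerings is at most $C$, and the hidden degree never exceeds
$$2^{\ell+wC}\le2^{r-1}<M.$$

After the last phase, every remaining term has at most $2s\ell$ factors, all affine. Collecting the public functions gives (4). ∎

## VI. Computational Complexity

### A. Complexity of Sharing and Evaluation

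**Theorem VI.1.** *Counting functions on $n$ bits have a three-server scheme whose key length, key generation time and evaluation time are all $2^{O((\log n\log\log n)^5)}$.*

*Proof.* Use Theorem V.3 and Proposition III.3. By (3), $\log R=O(Ct\ell)=O(r)$. The vector $\phi(u)$ has length $2^{O(s\ell^2)}$. Key generation takes time polynomial in these two lengths.

The proof of Theorem V.3 builds a forest of product terms which depends only on $f$ and $n$, so each server can construct it. It has at most $4^\ell$ roots. Each path contains at most $C$ lowerings, with at most $2^{r+s}$ children each, and at most $s\ell$ splittings, with at most $4^\ell$ children each. Hence the forest has $2^{O(sC)}$ nodes. The field $\mathbb K$ and the functions $\nu_\zeta$ are found in time $2^{O(s)}$. At each lowering, the polynomials $\tilde z_i$ can be expanded in time $2^{O(r)}$.

We do not expand the hidden polynomials. Each is stored as one elementary symmetric polynomial from (9), followed by at most $C$ substitutions $\gamma\mapsto\gamma+\zeta^{-1}\sigma_\gamma$. To evaluate it at a point over $\mathbb K$, apply the substitutions to that point from the last to the first. Each requires at most $rR$ elementary symmetric polynomials on lists of length at most $4^w(n\ell+1)^t$. One evaluation therefore takes time $2^{O(r)}$.

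The first server adds the values (7) over all lowering nodes. The other servers visit each leaf $FH$, expand the product $F$ of at most $2s\ell$ affine forms, and multiply by $H(\rho)$. Summing over the leaves gives the $c_T(\rho)$.

All these costs are $2^{O(sC)}$, and $sC=50\,rb^2\ell^2=O(\ell^5\log^5\ell)$. ∎

### B. Point Functions and Constant-Depth Circuits

**Corollary VI.2.** *There is a perfectly private three-server DPF with domain $\{0,1\}^n$ and outputs in $\mathbb F_2$ whose key length, key generation time and evaluation time are all $2^{O((\log n\log\log n)^5)}$.*

*Proof.* To share the function with value $\xi\in\{0,1\}$ at $x$ and $0$ elsewhere, apply Theorem VI.1 to the string consisting of $(x,\xi)$ and its complement. For each $y$, the Hamming distance from $(x,\xi)$ to $(y,1)$ is the sum of a set of coordinates of this string, and that set depends only on $y$. The indicator that this distance is zero is a counting function, and it equals $\xi\,\delta_y(x)$. ∎

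**Corollary VI.3.** *Fix a depth and a modulus. The $\mathsf{ACC}^0$ circuits with these parameters, $n$ inputs and size at most $S\ge n$ have a three-server scheme with key length and running times $2^{(\log S)^{O(1)}}$. The keys do not depend on the circuit.*

*Proof.* We use the theorem of Beigel and Tarui [17] in its algorithmic form [18]. There are bounds $S'=2^{(\log S)^{O(1)}}$ and $d=(\log S)^{O(1)}$ such that any such circuit can be converted, in time $S'$, into a symmetric function of at most $S'$ conjunctions of at most $d$ literals each.

The user forms the string containing $S'$ copies of the value of every conjunction of at most $d$ literals. Its length is at most $S'(2n+1)^d$. Each circuit is a counting function of this string, so Theorem VI.1 applies. ∎

## VII. Comparison with Other Constructions

The table lists three-server DPFs over $\mathbb F_2$ with domain $\{0,1\}^n$.

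| Construction | Privacy | Logarithm of key length | Quasipolynomial evaluation |
|---|---|---|---|
| [11] | statistical | $O(\sqrt{n\log n})$ | no |
| [2] | perfect | $O(\log^3n)$ | left open |
| Theorem IV.2 | perfect | $O(\log^2n\,(\log\log n)^3)$ | not claimed |
| Corollary VI.2 | perfect | $O((\log n\log\log n)^5)$ | yes |

For linear binary three-query LDCs, Corollary IV.3 improves the length $2^{2^{O((\log\log N)^3)}}$ of [2, Theorem 3]. That theorem also gives a binary code of length $2^{2^{O((\log\log N)^2)}}$, whose guaranteed success probability is $3/4-o(1)$ even without corruption. Our code is linear and decodes uncorrupted words exactly.

## VIII. Conclusion and Future Work

We have combined the mod-$M$ transform with interpolation from a congruence class to reduce public degree in characteristic two. This gives shorter linear binary three-query LDCs. It also gives three-server schemes with quasipolynomial running time for point functions and $\mathsf{ACC}^0$.

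Three questions remain. The first is whether the factor $(\log\log n)^3$ in Theorem IV.2 can be removed. The second is whether one scheme can have both the key length of Theorem IV.2 and a matching evaluation time. The third is whether efficient evaluation extends to branching programs, for which we know no analogue of the splitting identity (8) that keeps the terms in a form suitable for lowering.
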